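\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Del Pezzo fibrations without twisted cylinders}
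\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:V\rightarrow W$ be a del Pezzo fibration of degree $2$ or $1$ over a rationally connected base of any dimension, and put $e=4$ or $6$ accordingly. We prove that if the divisor $eK_{W}+\lceil eM\rceil$ is effective, where $M$ is a moduli divisor depending only on the generic fiber, then $V$ is not birational to a conic bundle. In particular it is irrational and contains no cylinder. Nothing is assumed about the singularities or the degenerate fibers of $V$. The proof rests on a non-ruledness criterion for divisors in smooth projective varieties, valid in all dimensions.
\end{abstract}
\maketitle

\section*{Introduction}

A \emph{cylinder} in a complex variety is a nonempty Zariski open subset of the form $Z\times\A^{1}$. Cylinders in projective varieties govern the additive group actions on their affine cones \cite{KPZ}, and the Minimal Model Program leads one to look for them in Mori fiber spaces. For a del Pezzo fibration $\pi:V\rightarrow W$ of degree $d$, Dubouloz and Kishimoto \cite{DK} determined when there is a \emph{vertical} cylinder, one whose affine lines lie in fibers of $\pi$. There is none when $d\leq4$. They also found, in each degree $d\leq4$, threefolds containing cylinders which are not vertical, and which they called \emph{twisted}. They observed that their obstruction says little about such cylinders.

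In order to exclude twisted cylinders from all models of $V$ at once, one has to show that $V$ is not birationally ruled. For threefolds over $\PP^{1}$ this is the rationality problem. In degree $d\leq2$, the method of maximal singularities has solved it for large classes of smooth total spaces \cite{Pu,Gr} and of total spaces with prescribed quotient singularities \cite{Kr,Ok}. Degeneration arguments apply to very general members of certain families, also over bases of higher dimension \cite{KO}. But the fibrations produced by the Minimal Model Program are neither smooth nor general. For conic bundles over rational surfaces there is a criterion free of such restrictions: Shokurov conjectured that a standard conic bundle with discriminant $\Delta\subset W$ is irrational if $|2K_{W}+\Delta|\neq\emptyset$, and Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ} recently proved this by means of quantum cohomology.

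Here we establish a criterion of the same kind for del Pezzo fibrations of degree $d\leq2$, over bases of any dimension. The generic fiber $S$ of such a fibration carries a Geiser or Bertini involution. Its fixed curve $R$ satisfies
\[
eK_{S}+2R\sim0,\qquad\text{where }e=4\text{ if }d=2\text{ and }e=6\text{ if }d=1.
\]

\begin{defn*}
The \emph{moduli divisor} $M$ of $\pi$ is the moduli part in the canonical bundle formula for the log Calabi-Yau pair $(S,\frac{2}{e}R)$. We say that $W$ is \emph{prepared} if it is smooth and projective, the fractional part of $eM$ has simple normal crossing support, and the moduli divisor on every higher model of $W$ is the pull-back of $M$.
\end{defn*}

The formula for $M$ is recalled in (\ref{eq:M}) below. The $\Q$-divisor $eM$ is well defined up to a principal divisor, and depends only on $S$. By \cite[Theorem 0.2]{Am}, the base becomes prepared after a birational modification. We say that a variety is \emph{birational to a conic bundle} if it has a rational fibration whose general fibers are rational curves. Our main result is the following.

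\begin{thm}\label{thm:main}
Let $\pi:V\rightarrow W$ be a dominant morphism of complex projective varieties whose generic fiber is a smooth del Pezzo surface of degree $d\leq2$ and Picard number one. Assume that $W$ is prepared and rationally connected, and that
\[
|eK_{W}+\lceil eM\rceil|\neq\emptyset.
\]
Then $V$ is not birational to a conic bundle. In particular $V$ is irrational, and no variety birational to $V$ contains a cylinder.
\end{thm}

For $W=\PP^{1}$ the hypothesis holds as soon as $\deg M>2-1/e$. We deduce for instance that a threefold del Pezzo fibration of degree $2$ with at least $64$ nodal fibers is irrational, whatever its other fibers and its singularities may be. The general double cover of $\PP^{1}\times\PP^{2}$ branched in bidegree $(2,4)$ is a conic bundle and has $54$ nodal fibers, so there is little room below this bound. We do not classify the fibrations for which the linear system in Theorem \ref{thm:main} is empty.

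The proof uses neither maximal singularities nor quantum cohomology. We embed a smooth model of $V$ as a divisor in a $\PP^{1}$-bundle and apply our second result.

\begin{thm}\label{thm:divisor}
Let $X$ be a smooth rationally connected divisor in a smooth complex projective variety $Y$, and let $D\in|eK_{Y}+(e+1)X|$, for some integer $e\geq2$, be a divisor which does not contain $X$. Let $P\subset\Pic(X)$ be the subgroup generated by the image of $\Pic(Y)$ and by the irreducible components of $D|_{X}$.

a) If $e\geq3$ and $P$ has finite index, then $X$ is not birational to a conic bundle.

b) If $e=2$ and $P=\Pic(X)$, then $X$ is not birationally ruled.
\end{thm}

Part b) contains the theorem of \cite{CKPZ}, see Example \ref{ex:other}. The idea of obstructing a fibration of a divisor by extending it to the ambient variety is classical for ample divisors, see the survey \cite{BI}. Our divisor is far from ample, and even for ample divisors the ample cone need not come from the ambient variety \cite{HLW}. The main point is that it does, up to modifications away from $X$, once the normal bundle of $X$ has been made equal to $-eK_{X}$. The study of an involution through the pair formed with its fixed divisor follows Prokhorov \cite{Pr}.

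The article has two sections. In the first one we deduce Theorem \ref{thm:main} from Theorem \ref{thm:divisor}, in a form which allows fibers of any dimension. Subsection \ref{sub:moved} contains the estimate which replaces a classification of degenerate fibers, subsection \ref{sub:embed} the construction of the embedding, and subsection \ref{sub:disc} a comparison of $M$ with the discriminant in degree $2$. The second section, which is independent of the first, proves Theorem \ref{thm:divisor}. Our terminology for pairs is that of \cite{KM}.

\section{Non-existence of cylinders in fibrations of degree $d\leq2$}

Throughout this section, $\pi:V\rightarrow W$ is a dominant morphism of projective varieties, with $W$ smooth and rationally connected, and $K=\C(W)$. We assume that the generic fiber $S$ is a smooth Fano variety over $K$, with an involution $\iota$ acting trivially on $\Pic(S)$, and that the divisorial part $R$ of the fixed locus of $\iota$ satisfies
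\[
eK_{S}+2R\sim0\qquad\text{for an integer }e\geq3.
\]
This covers the surfaces of Theorem \ref{thm:main}. It also covers, for example, sextic double solids ($e=6$) and double Veronese cones ($e=3$). The variety $V$ is rationally connected by \cite{GHS}.

Fix a rational $e$-canonical form $\omega$ on $S$ with divisor $-2R$. It is unique up to a factor in $K^{*}$, so $\iota^{*}\omega=\pm\omega$. An \emph{admissible form} is a rational $e$-canonical form $\Theta=\omega\otimes\eta$ on $V$, where $\eta$ is a nonzero rational $e$-canonical form on $W$. For a prime divisor $u$ on a smooth model of $W$, we put
\[
\lambda_{\Theta}(u)=\min_{E}\frac{\ord_{E}\Theta+e}{m_{E}},
\]
where $E$ ranges over the prime divisors on smooth models of $V$ such that $\ord_{E}|_{K}=m_{E}\ord_{u}$ with $m_{E}\geq1$. Thus $\lambda_{\Theta}(u)/e$ is the log canonical threshold of the fiber over the generic point of $u$, with respect to the sub-pair $(V,-\frac{1}{e}\dv\Theta)$. The minimum is attained on a log resolution because $(S,\frac{2}{e}R)$ is klt. The moduli divisor is given by
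\begin{equation}\label{eq:M}
eM=\sum_{u\subset W}\mu_{u}(\omega)\,u,\qquad\mu_{u}(\omega)=\lambda_{\Theta}(u)-e-\ord_{u}\eta,
\end{equation}
and does not depend on $\eta$. We write $a_{W}(u)\geq1$ for the log discrepancy of $u$ over $W$. The hypothesis of Theorem \ref{thm:main} translates as follows into a property of the generic fiber.

\begin{lem}\label{lem:translate}
If $W$ is prepared, then $|eK_{W}+\lceil eM\rceil|\neq\emptyset$ if and only if there is an admissible form $\Theta$ such that
\begin{equation}\label{eq:hyp}
\lambda_{\Theta}(u)>e-1\quad\text{for every prime divisor }u\text{ over }W.
\end{equation}
\end{lem}

\begin{proof}
Put $G=\dv\eta+eM$. Since $M$ is compatible with pull-back, $\lambda_{\Theta}(u)=e\,a_{W}(u)+\ord_{u}G$ for all $u$. So (\ref{eq:hyp}) holds for the divisors $u\subset W$ exactly when $\lceil G\rceil\geq0$. In that case the negative part of $G$ has simple normal crossing support and coefficients less than $1$. Hence $\ord_{u}G>-a_{W}(u)$ for all $u$, and $\lambda_{\Theta}(u)>(e-1)a_{W}(u)\geq e-1$.
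\end{proof}

A variety which contains a cylinder is birationally ruled. Theorem \ref{thm:main} is therefore a special case of the next statement, in which $W$ need not be prepared.

\begin{thm}\label{thm:general}
If some admissible form satisfies (\ref{eq:hyp}), then $V$ is not birational to a conic bundle.
\end{thm}

We record two consequences in degree $2$ whose hypotheses can be read from an equation. They are proved in subsection \ref{sub:disc}.

\begin{cor}\label{cor:64}
Let $\pi:V\rightarrow\PP^{1}$ be a del Pezzo fibration of degree $2$. If at least $64$ of its fibers are singular del Pezzo surfaces with only singularities of type $A_{1}$, $A_{2}$ or $A_{3}$, then $V$ is not birational to a conic bundle.
\end{cor}

\begin{cor}\label{cor:disc}
Let $\mathcal{E}$ be a vector bundle of rank $3$ and $\mathcal{L}$ a line bundle on $W$, and let $g\in H^{0}(W,\Sym^{4}\mathcal{E}\otimes\mathcal{L}^{2})$ be a quartic form with discriminant divisor $\Delta$. Assume that the generic fiber of $V=\{y^{2}=g\}\rightarrow W$ is smooth of Picard number one, that the components of $\Delta$ have multiplicity at most $8$, and that $(W,\frac{1}{36}\Delta)$ is canonical. If $|4K_{W}+4\det\mathcal{E}+6\mathcal{L}|\neq\emptyset$, then $V$ is not birational to a conic bundle.
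\end{cor}

\subsection{\label{sub:moved}Vertical divisors which are moved by the involution}

On a smooth model of $V$, the involution usually acts nontrivially on the Picard group, because it permutes components of degenerate fibers. The following estimate forces an admissible form satisfying (\ref{eq:hyp}) to vanish on such components.

\begin{prop}\label{prop:moved}
Let $\Theta$ be an admissible form, and let $E$ be a prime divisor on a smooth model of $V$ such that $\ord_{E}|_{K}=\ord_{u}$ and $\iota E\neq E$. Then
\[
\ord_{E}\Theta+e\geq\lambda_{\Theta}(u)+1.
\]
\end{prop}

\begin{proof}
Suppose the contrary, and choose a rational number $\lambda<\lambda_{\Theta}(u)$ with $\ord_{E}\Theta+e<\lambda+1$. Let $U$ be a smooth affine model of $W$ on which $u$ is a principal divisor. Let $X\rightarrow U$ be a projective $\iota$-equivariant model of $S$, with $X$ smooth, such that $E$ is a component of the fiber $X_{u}$ and $X_{u}\cup R$ has simple normal crossings. Here $R$ also denotes the closure of $R$. After shrinking $U$ around the generic point of $u$, all components $F$ of $X_{u}$ dominate $u$, and $\dv\Theta+2R$ is supported on $X_{u}$. The numbers
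\[
a_{F}=\frac{\ord_{F}\Theta+e-m_{F}\lambda}{e}
\]
are positive, $a_{E}=a_{\iota E}<1/e$, and $K_{X}+\frac{2}{e}R+\sum(1-a_{F})F\sim_{\Q}0$. For a small rational $\delta>0$, put
\[
\Gamma=\frac{2}{e}R+(1-a_{E})(E+\iota E)+(1-\delta)\sum_{F\neq E,\iota E}F.
\]
The pair $(X,\Gamma)$ is klt and $\iota$-invariant, $\Gamma$ is big over $U$, and
\[
K_{X}+\Gamma\sim_{\Q}N=\sum_{F\neq E,\iota E}(a_{F}-\delta)F,
\]
where all coefficients are positive.

By \cite{BCHM}, applied to the quotient pair, $(X,\Gamma)$ has an equivariant minimal model $(X',\Gamma')$ over $U$. All steps are negative on $N$, so $X\dashrightarrow X'$ is an isomorphism outside $\Supp N$ and contracts none of $R$, $E$, $\iota E$. The transform of $N$ is nef over $U$, and is supported on a proper subset of the components of a connected fiber. It is therefore zero, by Zariski's lemma. Thus $X'_{u}=E+\iota E$.

Let $\xi$ be the generic point of a component of $R\cap X'_{u}$. It has codimension $2$ in $X'$ and is fixed by $\iota$, so it lies on both $E$ and $\iota E$. A general surface section of $(X',\Gamma')$ through a general point of the closure of $\xi$ is a klt pair. Its underlying germ is a quotient of $(\C^{2},0)$ by a finite group acting freely outside the origin, and the pull-back of the boundary to $\C^{2}$ is klt. But the multiplicity of this pull-back at the origin is at least $\frac{2}{e}+2(1-a_{E})>2$, a contradiction.
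\end{proof}

\subsection{\label{sub:embed}Embedding a smooth model in a $\PP^{1}$-bundle}

We now prove Theorem \ref{thm:general}. Take a smooth projective $\iota$-equivariant model of $V$ over $W$ with generic fiber $S$, and blow up the components of the fixed locus which have codimension at least $2$. The result is a smooth projective variety $X$ on which the fixed locus of $\iota$ is a smooth divisor $R_{X}\supset R$. The quotient $q:X\rightarrow Z=X/\iota$ is a double cover of a smooth variety. Let $\Theta$ satisfy (\ref{eq:hyp}), and put
\[
D_{X}=\dv\Theta+2R_{X}.
\]

\begin{lem}\label{lem:DX}
The divisor $D_{X}$ is effective and does not contain $R$. Its components, together with $q^{*}\Pic(Z)$, generate a subgroup of finite index in $\Pic(X)$.
\end{lem}

\begin{proof}
The only horizontal poles of $\Theta$ are the double poles along $R$. Let $E\subset X$ be a prime divisor which does not dominate $W$. The restriction of $\ord_{E}$ to $K$ is divisorial, say $m_{E}\ord_{u}$, and $\ord_{E}\Theta+e>m_{E}(e-1)$. Hence $\ord_{E}\Theta\geq0$, and the inequality is strict if $m_{E}\geq2$. By Proposition \ref{prop:moved} it is also strict if $m_{E}=1$ and $\iota E\neq E$. So $D_{X}$ is effective and contains every vertical prime divisor which is not invariant.

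Let $N$ be a divisor on $X$. The class of $N+\iota N$ comes from $Z$. Since $\iota$ acts trivially on $\Pic(S)$, the divisor $N-\iota N$ is linearly equivalent to a combination of components of $R_{X}$ and of vertical prime divisors $E$. Applying $1-\iota$, we see that $2(N-\iota N)$ is equivalent to a combination of the divisors $E-\iota E$. Thus $4N$ belongs to the subgroup in question.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Write $q_{*}\mathcal{O}_{X}=\mathcal{O}_{Z}\oplus\mathcal{O}_{Z}(-L)$, so that $q^{*}L\sim R_{X}$ and $K_{X}\sim q^{*}(K_{Z}+L)$. The decomposition of $H^{0}(X,eK_{X}+2R_{X})$ into eigenspaces of $\iota$ is
\[
H^{0}(Z,eK_{Z}+(e+2)L)\oplus H^{0}(Z,eK_{Z}+(e+1)L),
\]
and the sections in the second summand vanish along $R_{X}$. The section $\Theta$ is an eigenvector which does not vanish along $R$. Hence $D_{X}=q^{*}D_{Z}$ for some $D_{Z}\in|eK_{Z}+(e+2)L|$.

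Let $p:Y\rightarrow Z$ be the $\PP^{1}$-bundle obtained by adding a section $Z_{\infty}$ to the total space of $\mathcal{O}_{Z}(L)$. It contains $X$ as a divisor disjoint from $Z_{\infty}$, and
\[
X\sim2Z_{\infty}+2p^{*}L,\qquad K_{Y}\sim-2Z_{\infty}+p^{*}(K_{Z}-L).
\]
It follows that $D=p^{*}D_{Z}+2Z_{\infty}$ belongs to $|eK_{Y}+(e+1)X|$, and $D|_{X}=D_{X}$. By Lemma \ref{lem:DX}, Theorem \ref{thm:divisor} a) applies.
\end{proof}

\subsection{\label{sub:disc}Complement: the moduli divisor and the discriminant in degree $2$}

Let $S$ be given by $y^{2}=g(x_{0},x_{1},x_{2})$, where $g$ is a quartic form over $K$. We can take for $\omega$ the pull-back of
\[
\omega_{g}=(x_{0}\,dx_{1}\wedge dx_{2}-x_{1}\,dx_{0}\wedge dx_{2}+x_{2}\,dx_{0}\wedge dx_{1})^{4}/g^{3}.
\]
The discriminant $\Disc(g)$ is an invariant of degree $27$ and weight $36$. Therefore $\Disc(g)\,\omega_{g}^{9}$ is unchanged by rescaling $g$ and by linear changes of coordinates, and so is the number
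\[
\sigma_{u}=9\mu_{u}(\omega_{g})+\ord_{u}\Disc(g).
\]

\begin{lem}\label{lem:sigma}
We have $\sigma_{u}\geq0$ for every $u$. If $g$ is integral at $u$ and its reduction is a curve with only singularities $A_{1}$, $A_{2}$, $A_{3}$, then $\mu_{u}(\omega_{g})=0$.
\end{lem}

\begin{proof}
By the Hurwitz formula, $\mu_{u}$ can be computed on $\PP^{2}$ instead of $S$, and a finite base change multiplies it by the ramification index. It is not affected by completing at $u$ or by extending the residue field. If the reduction $C$ of $g$ is as in the second assertion, then $(\PP^{2},\frac{3}{4}C)$ is log canonical, and $\mu_{u}(\omega_{g})=0$ by inversion of adjunction.

For the first assertion we may work over $k[[t]]$, with $k$ algebraically closed, and make finite base changes. By semistable reduction in geometric invariant theory \cite{MFK}, we can assume that the reduction of $g$ is semistable with closed orbit. Then either it has only singularities $A_{1}$, $A_{2}$, $A_{3}$, and we are done, or it is the square of a smooth conic $c$. The normal slice to the orbit of $c^{2}$ is the space of binary octics. Applying semistable reduction once more, in this slice, we get
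\[
g=c^{2}+t^{2N}g',\qquad N>0,
\]
where the reduction of $g'$ cuts out on the conic a divisor with no point of multiplicity greater than $4$ (compare \cite[Section 5]{OSS}).

Consider the model $\{t^{N}z=c\}\subset\PP(1,1,1,2)$ of $\PP^{2}$. Its special fiber is $\PP(1,1,4)$. The curve $z^{2}+g'=0$ in this fiber misses the vertex and has at worst $A_{3}$ singularities, so with coefficient $\frac{3}{4}$ it gives a log canonical pair. On this model $\omega_{g}$ is $t^{4N-6N}$ times a relative $4$-canonical form with no zero or pole along the special fiber. Hence $\mu_{u}(\omega_{g})=-2N$.

On the other hand, $\Disc$ has multiplicity $14$ at $c^{2}$. Indeed, the total space in $\PP^{2}\times\PP^{1}$ of a general pencil through $c^{2}$ has Euler number $3+8=11$. The smooth members have Euler number $-4$ and the double conic has Euler number $2$. So the other singular members account for $11+8-6=13$ of the $27$ zeros of $\Disc$ on the pencil. We conclude that $\sigma_{u}\geq-18N+28N>0$.
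\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:64}]
A principal divisor on $\PP^{1}$ has degree zero, so $36\deg M=\sum_{u}\sigma_{u}$. Near each of the given fibers, $V$ is a double cover of a $\PP^{2}$-bundle, and the branch curve of the fiber has the same singularity types as the fiber. Lemma \ref{lem:sigma} gives $\sigma_{u}\geq1$ at these points and $\sigma_{u}\geq0$ elsewhere. Hence $\deg4M\geq64/9>7$, so $\deg(4K_{\PP^{1}}+\lceil4M\rceil)\geq0$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
The forms $\omega_{g}$ attached to local trivializations of $\mathcal{E}$ and $\mathcal{L}$ are local generators of $(\det\mathcal{E})^{4}\otimes\mathcal{L}^{6}$. A nonzero section of $4K_{W}+4\det\mathcal{E}+6\mathcal{L}$ is thus an admissible form $\Theta$ which is locally $\omega_{g}\otimes\eta$ with $\eta$ regular. By Lemma \ref{lem:sigma},
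\[
\lambda_{\Theta}(u)\geq4a_{W}(u)+\mu_{u}(\omega_{g})\geq4a_{W}(u)-\tfrac{1}{9}\ord_{u}\Delta.
\]
The right hand side is at least $4-\frac{8}{9}$ if $u\subset W$. It is at least $4$ if $u$ is exceptional, since then $\ord_{u}\Delta\leq36(a_{W}(u)-1)$. So (\ref{eq:hyp}) holds.
\end{proof}

\begin{example}
For a double cover of $\PP^{n}\times\PP^{2}$ branched in bidegree $(2m,4)$, the linear system of Corollary \ref{cor:disc} is nonempty exactly when $3m\geq2n+2$. For $n\geq2$ this range includes Fano varieties, namely those with $m\leq n$.

In degree $1$, let $V$ be given by $y^{2}=z^{3}+az+b$, where $a$ and $b$ are sections of $\Sym^{4}\mathcal{E}$ and $\Sym^{6}\mathcal{E}$ for a bundle $\mathcal{E}$ of rank $2$. If all fibers have only singularities $A_{1},\ldots,A_{5}$ or $D_{4}$, then their branch curves have log canonical threshold at least $\frac{2}{3}$, and $6M\sim6\det\mathcal{E}$. The hypothesis of Theorem \ref{thm:main} then reads $|6(K_{W}+\det\mathcal{E})|\neq\emptyset$.
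\end{example}

\section{Non-ruled divisors in smooth projective varieties}

This section is devoted to Theorem \ref{thm:divisor}. We put $n=\dim X$ and argue by contradiction. So we assume that there is a rational fibration $\varphi:X\dashrightarrow T$ in rational curves, over a projective variety $T$, which in case b) has a rational section. We first normalize the embedding, then show that all ample classes of $X$ extend, and finally extend $\varphi$ itself. The stable and augmented base loci are denoted by $\B$ and $\B_{+}$.

\subsection{Normalization of the embedding and extension of ample classes}

\subsubsection{Step 1: The normal bundle}

\begin{lem}\label{lem:normalize}
We may assume that $\varphi$ is a morphism, that $D\cap X=\emptyset$, and that $P$ is the image of $\Pic(Y)$. In particular
\begin{equation}\label{eq:normal}
X|_{X}\sim-eK_{X}.
\end{equation}
\end{lem}

\begin{proof}
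Let $\tau:Y_{1}\rightarrow Y$ be the blow-up of a smooth subvariety of $X$, of codimension $r\geq1$ in $X$. Let $F$ be its exceptional divisor and $X_{1}$ the proper transform of $X$. Then
\[
D_{1}=\tau^{*}D+(er-e-1)F\sim eK_{Y_{1}}+(e+1)X_{1}.
\]
If $r\geq2$, then $D_{1}$ is effective and the hypotheses of the theorem are preserved. After a sequence of such blow-ups, $\varphi$ is a morphism and the components of $D|_{X}$ are smooth.

Now take for center a component $E$ of $D|_{X}$. Then $X_{1}\simeq X$, the divisor $D_{1}=\tau^{*}D-F$ is effective, $F|_{X_{1}}=E$ and $D_{1}|_{X_{1}}=D|_{X}-E$. After finitely many such steps $D|_{X}=0$, and each of its original components is the restriction of a divisor on $Y$. Formula (\ref{eq:normal}) follows by adjunction.
\end{proof}

We keep these assumptions from now on. By a \emph{modification away from $X$} we mean a birational morphism $\tau:Y_{1}\rightarrow Y$ from a smooth projective variety which is an isomorphism over a neighborhood of $X$. The assumptions remain true on $Y_{1}$, with the divisor $\tau^{*}D+eK_{Y_{1}/Y}$.

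\subsubsection{Step 2: Adjoint divisors}

The next lemma is a version of the usual extension of pluricanonical forms by means of minimal models. The divisor $D$ serves to exclude Mori fiber spaces.

\begin{lem}\label{lem:mmp}
Let $A$ be an ample $\Q$-divisor on $Y$ such that $\kappa(K_{X}+A|_{X})\geq0$, and let $L=K_{Y}+X+A$. Then the following hold:

a) $X\not\subset\B(L)$, and there is a birational contraction $\psi:Y\dashrightarrow Y'$, which is an isomorphism outside $\B(L)$, such that $Y'$ has canonical singularities and $L'=\psi_{*}L$ is semiample.

b) On $X'=\psi_{*}X$ we have $\kappa(L'|_{X'})\geq\kappa(K_{X}+A|_{X})$.

c) If $K_{X}+A|_{X}$ is ample, then $\B(L)\cap X=\emptyset$.
\end{lem}

\begin{proof}
The divisor $X+A$ is $\Q$-linearly equivalent to a big klt boundary. So the $L$-MMP with scaling of $A$ exists and terminates \cite[Corollary 1.4.2]{BCHM}. Denote its models by $Y_{i}$, and transforms of divisors by the same index. Each contracted ray is negative on $L_{i}$ and trivial on $L_{i}+sA_{i}$ for some $s>0$. It is thus positive on $A_{i}$ and negative on $K_{Y_{i}}+X_{i}$. As long as $X$ is not contracted, the pair $(Y_{i},X_{i})$ is therefore canonical, and so is $Y_{i}$.

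Having fixed this program, we replace $A$ by $\frac{1}{N}A_{0}$, where $N\geq2$ and $A_{0}$ is a general member of the very ample system $|NA|$. Put $G=A_{0}\cap X$. Consider a model $Y_{i}$ on which $X$ is not contracted. The pair $(Y_{i},X_{i}+A_{i})$ is plt, so $X_{i}$ is normal and $L_{i}|_{X_{i}}=K_{X_{i}}+\Delta_{i}$ with $\Delta_{i}\geq0$. Moreover $\Delta_{i}\geq\frac{1}{N}G_{i}$, because $Y\dashrightarrow Y_{i}$ is an isomorphism at the generic points of $G$. Since $(X,\frac{1}{N}G)$ is canonical, a section of $k(K_{X}+\frac{1}{N}G)$ is a rational $k$-canonical form which, on any model of $X$, has no pole except along $G$. For $k$ sufficiently divisible we obtain an inclusion
\begin{equation}\label{eq:inclusion}
H^{0}(X,k(K_{X}+A|_{X}))\subset H^{0}(X_{i},k(K_{X_{i}}+\Delta_{i})).
\end{equation}
In particular $X_{i}$ is not covered by curves negative on $L_{i}$, so the next contraction is generically finite on $X_{i}$. By induction, $X$ is never contracted.

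Suppose that the program ends with a Mori fiber space $Y_{i}\rightarrow Q$. It is generically finite on $X_{i}$, so its general fiber $C$ is a smooth rational curve with $K_{Y_{i}}\cdot C=-2$. As $(K_{Y_{i}}+X_{i})\cdot C<0$, we get $X_{i}\cdot C\leq1$ and $D_{i}\cdot C\leq1-e<0$, which is absurd. So the program ends with a model $Y'$ on which $L'$ is nef, hence semiample by the base point free theorem.

Let $p:\tilde{Y}\rightarrow Y$ and $q:\tilde{Y}\rightarrow Y'$ be a common resolution on which the transform $\tilde{X}$ of $X$ is smooth. We have $p^{*}L=q^{*}L'+F$, where $F$ is effective and does not contain $\tilde{X}$. Since $-F$ is $p$-nef, $\Supp F$ is a union of fibers of $p$ \cite[Lemma 3.39]{KM}. Hence $\B(L)\subset p(\Supp F)$ does not contain $X$. The curves contracted at each step lie in the stable base locus, so a) follows. Assertion b) follows from (\ref{eq:inclusion}). Finally, (\ref{eq:inclusion}) shows that the pull-back to $\tilde{X}$ of every section of $k(K_{X}+A|_{X})$ vanishes along $kF|_{\tilde{X}}$. If $K_{X}+A|_{X}$ is ample, this forces $F\cap\tilde{X}=\emptyset$, and c) follows.
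\end{proof}

\subsubsection{Step 3: The ample cone}

We need the following facts from \cite[Proposition 1.1 and Theorem 5.7]{ELMNP}. For a class $\xi\in N^{1}(Y)_{\mathbb{R}}$, the locus $\B_{+}(\xi)$ has no isolated point. If $Z$ is one of its irreducible components, then the restricted volume $\vol_{Y|Z}(\xi')$ tends to $0$ as the rational class $\xi'$ tends to $\xi$.

\begin{prop}\label{prop:ample}
Every ample class $\theta\in N^{1}(X)_{\Q}$ is the restriction of an ample $\Q$-divisor on some modification of $Y$ away from $X$.
\end{prop}

\begin{proof}
Let $\mathcal{C}\subset N^{1}(Y)_{\mathbb{R}}$ be the open convex cone of classes $\xi$ such that $\B_{+}(\xi)\cap X=\emptyset$. Let $\mathcal{N}$ be its image in $N^{1}(X)_{\mathbb{R}}$. The restriction map is surjective by Lemma \ref{lem:normalize}, so $\mathcal{N}$ is a nonempty open convex subcone of the ample cone of $X$.

Let $\xi\in\mathcal{C}$ be rational. Subtracting a small ample class and resolving the base ideal of a multiple, we find a modification $\tau:Y_{1}\rightarrow Y$ away from $X$ such that
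\begin{equation}\label{eq:decomp}
\tau^{*}\xi\equiv A+F,\qquad A\text{ ample},\quad F\geq0,\quad F\cap X=\emptyset.
\end{equation}
Conversely, if $A$ is an ample $\Q$-divisor on such a modification, then $\tau_{*}A\in\mathcal{C}$. So the rational points of $\mathcal{N}$ are exactly the classes which extend as in the statement, and we must show that $\mathcal{N}$ is the whole ample cone. We prove three claims.

(i) \emph{If $\theta\in\mathcal{N}$, $s>0$ and $\theta+sK_{X}$ is ample, then $\theta+sK_{X}\in\mathcal{N}$.} Suppose first that $\theta$ and $s$ are rational, and write $\theta=A|_{X}$ with $A$ ample on a modification $Y_{1}$. Apply Lemma \ref{lem:mmp} c) on $Y_{1}$ to $(1-\delta)A/s$, for a small rational $\delta>0$. It shows that the stable base locus of $(1-\delta)A+s(K_{Y_{1}}+X)$ misses $X$. Hence so does the augmented base locus of $A+s(K_{Y_{1}}+X)$, and the restriction $\theta+sK_{X}$ of this class lies in $\mathcal{N}$. In general, take $\delta>0$ small, and rational $\theta'$ and $s'$ very close to $(1-\delta)\theta$ and $s$. Then $\theta'+s'K_{X}\in\mathcal{N}$, and its difference with $\theta+sK_{X}$ is close to $\delta\theta$, hence lies in $\mathcal{N}$ too.

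(ii) \emph{If $\xi\in\overline{\mathcal{C}}$ and $\xi|_{X}$ is ample, then $\xi+\varepsilon X\in\mathcal{C}$ for every small rational $\varepsilon>0$.} Choose $\varepsilon$ such that $(\xi+\varepsilon X)|_{X}$ is ample, and rational classes $\xi_{j}\in\mathcal{C}$ tending to $\xi$. Let $A_{j}$ be the ample divisor attached to $\xi_{j}$ by (\ref{eq:decomp}), on a modification $Y_{j}$. For large $j$ the divisor $A_{j}+\varepsilon X$ is ample. Indeed, after subtracting a small ample divisor it is still nonnegative on the curves in $X$, and on the other curves because these meet $X$ nonnegatively.

Let $Z\subset Y$ be a subvariety of dimension $k\geq1$ which meets $X$, and let $Z_{j}\subset Y_{j}$ be its proper transform. Then $\vol_{Y|Z}(\xi_{j}+\varepsilon X)\geq(A_{j}+\varepsilon X)^{k}\cdot Z_{j}$. If $Z\subset X$, the right hand side equals $((\xi_{j}+\varepsilon X)|_{X})^{k}\cdot Z$. If $Z\not\subset X$, it equals
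\[
A_{j}^{k}\cdot Z_{j}+\varepsilon\sum_{i=0}^{k-1}A_{j}^{i}(A_{j}+\varepsilon X)^{k-1-i}\cdot X\cdot Z_{j}\ \geq\ \varepsilon\,(\xi_{j}|_{X})^{k-1}\cdot(X\cdot Z).
\]
In both cases we have a lower bound with a positive limit. By the facts recalled above, $Z$ is not a component of $\B_{+}(\xi+\varepsilon X)$. So this locus misses $X$.

(iii) \emph{Every $\theta\in\overline{\mathcal{N}}$ is the restriction of a class in $\overline{\mathcal{C}}$.} Let $\theta_{j}\in\mathcal{N}$ be rational classes tending to $\theta$. Write $\theta_{j}=A_{j}|_{X}$ with $A_{j}$ ample on a modification $\tau_{j}:Y_{j}\rightarrow Y$, and put $\xi_{j}=(\tau_{j})_{*}A_{j}\in\mathcal{C}$. It is enough to show that the sequence $(\xi_{j})$ is bounded.

Let $\ell$ be a very free rational curve in $X$. By (\ref{eq:normal}) we have $X\cdot\ell>0$, so $\ell$ is very free in $Y$. Its deformations through a general point of $Y$ therefore cover a dense subset of $Y$. So the multiplicity of an effective divisor at that point is at most its degree on $\ell$, which gives $\vol(\zeta)\leq(\zeta\cdot\ell)^{n+1}$ for every big rational class $\zeta$. For a fixed ample divisor $H$ on $Y$ we get
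\[
H^{n}\cdot\xi_{j}\leq(\tau_{j}^{*}H+A_{j})^{n+1}\leq\vol(H+\xi_{j})\leq(H\cdot\ell+\theta_{j}\cdot\ell)^{n+1}.
\]
The $\xi_{j}$ are thus pseudoeffective classes of bounded degree, and they form a bounded set.

To conclude, let $\theta\in\overline{\mathcal{N}}$ be ample. By (iii), (ii) and (\ref{eq:normal}), the class $\theta-\varepsilon eK_{X}$ lies in $\mathcal{N}$ for some $\varepsilon>0$. Then (i), with $s=\varepsilon e$, gives $\theta\in\mathcal{N}$. So $\mathcal{N}$ is open and closed in the ample cone, and is equal to it.
\end{proof}

\subsection{Extension of a fibration in rational curves}

Let $f\simeq\PP^{1}$ be a general fiber of $\varphi:X\rightarrow T$. By (\ref{eq:normal}),
\[
X\cdot f=2e,\qquad K_{Y}\cdot f=-2e-2.
\]
The normal bundle of $f$ in $Y$ is an extension of $\mathcal{O}_{\PP^{1}}(2e)$ by a trivial bundle, so $f$ is free in $Y$.

\begin{lem}\label{lem:surface}
There is a smooth projective surface $\Sigma$ containing $f$ such that $f^{2}=2e$ and $|eK_{\Sigma}+(e+1)f|\neq\emptyset$. In case b) of Theorem \ref{thm:divisor}, some divisor on $\Sigma$ has degree $1$ on $f$.
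\end{lem}

\begin{proof}
Choose an ample $\Q$-divisor $\theta$ on $X$ with $\theta\cdot f=2$. After adding to it the pull-back of a sufficiently ample divisor on $T$, we have $\kappa(K_{X}+\theta)=n-1$. On $X$, numerical and $\Q$-linear equivalence coincide. By Proposition \ref{prop:ample}, after replacing $Y$ by a modification away from $X$, we may therefore assume that $\theta\sim_{\Q}A|_{X}$ with $A$ ample on $Y$.

Apply Lemma \ref{lem:mmp} to $A$, and let $h:Y'\rightarrow T'$ be the fibration with connected fibers defined by $L'$. Since $L\cdot f=0$ and $X\not\subset\B(L)$, a general $f$ is disjoint from $\B(L)$. So $\psi$ is an isomorphism near $f$, and we can regard $f$ as a free curve in the smooth locus of $Y'$. It is contracted by $h$, and Lemma \ref{lem:mmp} b) gives $\dim h(X')=n-1$. The deformations of $f$ cover a dense subset of $Y'$. They are all contracted by $h$, and they all meet $X'$ because $X'\cdot f>0$. Hence $T'=h(X')$.

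A general fiber $\Sigma'$ of $h$ is thus a surface with Du Val singularities. The curve $X'\cap\Sigma'$ is reduced and is a disjoint union of general fibers of $\varphi$. These lie in the smooth locus of $\Sigma'$, and have self-intersection $-K_{Y}\cdot f-2=2e$. By the Hodge index theorem there is only one of them. Restricting $\psi_{*}D$ to $\Sigma'$, we see that $|eK_{\Sigma'}+(e+1)f|\neq\emptyset$. We take for $\Sigma$ the minimal resolution of $\Sigma'$, which is crepant.

In case b), the closure of a rational section of $\varphi$ has degree $1$ on $f$, and its class is the restriction of a divisor on $Y$. Since $\psi$ is an isomorphism near $f$, this divisor induces a divisor on $\Sigma$ of degree $1$ on $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisor}]
The surface $\Sigma$ contains a smooth rational curve of positive self-intersection, so it is rational. Since $H^{1}(\Sigma,\mathcal{O}_{\Sigma})=0$, the system $|f|$ is base point free and maps $\Sigma$ birationally onto a surface of degree $2e$ in $\PP^{2e+1}$. By del Pezzo's classification of surfaces of minimal degree \cite{EH}, the image is either a rational normal scroll, possibly a cone, or the Veronese surface in $\PP^{5}$.

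In the first case $\Sigma$ is covered by rational curves $C$ with $f\cdot C=1$. A general such curve satisfies $K_{\Sigma}\cdot C\leq-2$, so that
\[
(eK_{\Sigma}+(e+1)f)\cdot C\leq1-e<0,
\]
contrary to Lemma \ref{lem:surface}. In the second case $e=2$, and $f$ is divisible by $2$ in $\Pic(\Sigma)$. This contradicts the last assertion of the same lemma.
\end{proof}

\begin{example}\label{ex:other}
Theorem \ref{thm:divisor} applies directly to smooth hypersurfaces in projective bundles over a rationally connected base $W$. If $\pi:V\rightarrow W$ is a standard conic bundle with discriminant $\Delta$, embedded in a $\PP^{2}$-bundle $Y$, then $2K_{Y}+3V$ is the pull-back of $2K_{W}+\Delta$. If the latter is effective, then $\Delta\neq\emptyset$, so $\Pic(V)$ is generated by $\pi^{*}\Pic(W)$ and $K_{V}$, and $V$ is not ruled. For $\dim W=2$ this is the theorem of \cite{CKPZ}.

Similarly, let $V\subset Y=\PP(\mathcal{E})$ be a smooth del Pezzo fibration of degree $3$, defined by a section of $\Sym^{3}\mathcal{E}\otimes\mathcal{L}$. Then $3K_{Y}+4V$ is the pull-back of $3K_{W}+3\det\mathcal{E}+4\mathcal{L}$. If this divisor is effective, $V$ is not birational to a conic bundle, and so contains no cylinder.
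\end{example}

\begin{thebibliography}{99}

\bibitem{Am} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

\bibitem{BI} M. C. Beltrametti and P. Ionescu, \emph{A view on extending morphisms from ample divisors}, Contemp. Math. \textbf{496} (2009), 71--110.

\bibitem{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{CKPZ} L. F. Cavenaghi, L. Katzarkov, D. Pomerleano and Z. Zhang, \emph{An atomic approach to Shokurov's conic-bundle conjecture}, arXiv:2610.41174.

\bibitem{DK} A. Dubouloz and T. Kishimoto, \emph{Cylinders in del Pezzo fibrations}, Israel J. Math. \textbf{225} (2018), 797--815.

\bibitem{ELMNP} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, M. Nakamaye and M. Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. \textbf{131} (2009), 607--651.

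\bibitem{EH} D. Eisenbud and J. Harris, \emph{On varieties of minimal degree (a centennial account)}, Proc. Sympos. Pure Math. \textbf{46} (1987), 3--13.

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{Gr} M. M. Grinenko, \emph{Birational properties of pencils of del Pezzo surfaces of degrees 1 and 2}, Sb. Math. \textbf{191} (2000), 633--653.

\bibitem{HLW} B. Hassett, H.-W. Lin and C.-L. Wang, \emph{The weak Lefschetz principle is false for ample cones}, Asian J. Math. \textbf{6} (2002), 95--99.

\bibitem{KPZ} T. Kishimoto, Yu. Prokhorov and M. Zaidenberg, \emph{$\mathbb{G}_{a}$-actions on affine cones}, Transform. Groups \textbf{18} (2013), 1137--1153.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Kr} I. Krylov, \emph{Birational geometry of del Pezzo fibrations with terminal quotient singularities}, J. Lond. Math. Soc. \textbf{97} (2018), 222--246.

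\bibitem{KO} I. Krylov and T. Okada, \emph{Stable rationality of del Pezzo fibrations of low degree over projective spaces}, arXiv:1701.08372.

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem{OSS} Y. Odaka, C. Spotti and S. Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler--Einstein metrics}, J. Differential Geom. \textbf{102} (2016), 127--172.

\bibitem{Ok} T. Okada, \emph{On birational rigidity of singular del Pezzo fibrations of degree 1}, Math. Ann. \textbf{376} (2020).

\bibitem{Pr} Yu. Prokhorov, \emph{On birational involutions of $\PP^{3}$}, Izv. Math. \textbf{77} (2013), 627--648.

\bibitem{Pu} A. V. Pukhlikov, \emph{Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces}, Izv. Math. \textbf{62} (1998), 115--155.

\end{thebibliography}

\end{document}
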